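# Large-order asymptotics of the primitive φ⁴ beta function and the limit law of Feynman periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact leading asymptotics of the sum of all primitive Feynman periods in four-dimensional $O(N)$-symmetric $\phi^4$ theory. The factorial growth and the power law are those predicted by instanton calculus. The constant exceeds the conjectured one by the factor $e^{(N+8)/18}$. We also prove that the normalised period of a random primitive graph converges, with all moments, to an explicit product over its short cycles. This disproves the log-Γ conjecture of Borinsky and Favorito.

## 1. Introduction

Borinsky's calculus of factorially divergent series [7] gives the asymptotic *number* of Feynman graphs without subdivergences [8]. For quantum field theory one wants the corresponding sum with each graph weighted by its four-dimensional Feynman integral. We determine the asymptotics of that sum.

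### Definitions

A *pairing* $G$ on $n\ge5$ labelled vertices is a perfect matching of $4n$ labelled half-edges, four at each vertex. Write $\partial S$ for the set of edges leaving a vertex set $S$. Call $G$ *primitive* if $|\partial S|\ge6$ whenever $2\le|S|\le n-2$. Such a $G$ is simple, and $|\partial S|\ge4$ for every nonempty proper $S$.

Deleting a vertex from the primitive pairings gives exactly the four-point $\phi^4$ graphs with $n-2$ loops and no subdivergences. The *period* of $G$ is
$$P(G)=\int\prod_{v=4}^n\frac{d^4x_v}{\pi^2}\prod_{uv\in E(G),\ u,v\neq3}\frac1{|x_u-x_v|^2},\qquad x_1=0,\quad |x_2|=1 .$$
It is independent of the labelling and equals the usual parametric period [21].

Let $T(G)$ be the average of $N^{\#\text{circuits}}$ over the $3^n$ ways of splitting the half-edges at each vertex into two pairs. In the normalisation of [10, 16], the primitive part of the beta function has the coefficients
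$$\beta^{\rm prim}_{n-1}=\frac{3}{N(N+2)}\cdot\frac{2}{(n-1)!\,24^{n-1}}\sum_{G\text{ primitive}}T(G)P(G).\tag{1}$$

### Previous results

Using Lipatov's heuristic instanton method [17], McKane, Wallace and de Alcantara Bonfim [19] predicted the growth of the full beta function in minimal subtraction. In the form of [16, (20)–(21)], the prediction is
$$\beta^{\rm MS}_m\sim C_\beta\,m!\,m^{3+N/2},\qquad C_\beta=\frac{36\cdot3^{(N+1)/2}}{\pi\,\Gamma(2+\frac N2)A^{2N+4}}\exp\Big[-\frac32-\frac{N+8}3\Big(\gamma+\frac34\Big)\Big],\tag{2}$$
where $\gamma$ is Euler's constant and $A$ is Glaisher's constant. A long-standing conjecture says that primitive graphs dominate, so that $\beta_m^{\rm prim}$ also obeys (2); see [19, 16, 4, 10].

To my knowledge, the rigorous results in four dimensions stop at exponential order. They include bounds $C^n$ for convergent graphs [11, 14] and Lipatov-type upper bounds on growth rates in the massive theory [18, 12].

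The sum (1) has been estimated numerically to 18 loops [1] and then to 50 loops [9]. For $N=1$, Borinsky and Favorito [10] fitted the constant as $0.055\pm0.015$, against $C_\beta\approx0.0242$. They also conjectured that the distribution of periods tends to a log-Γ law. In a tropical model, numerical evidence speaks against primitive dominance [2].

### New results

**Theorem 1.** *For every integer $N\ge1$, as $m\to\infty$,*
$$\beta^{\rm prim}_m\sim e^{(N+8)/18}\,C_\beta\;m!\,m^{3+N/2}.$$
*For $N=1$ the constant is $144\,e^{-13/4-3\gamma}\pi^{-3/2}A^{-6}\approx0.0399$.*

Thus the conjectured constant for the primitive sum is wrong, and the prediction (2) and the conjecture $\beta^{\rm prim}_m\sim\beta^{\rm MS}_m$ cannot both hold. We do not prove (2) itself.

For the second theorem put $s(a)=a(a+1)(2a+1)/6$ and
$$\mu_j=\frac{3^j}{2j},\qquad t_j=\sum_{a\ge1}s(a)\Big(\frac2{a(a+1)}\Big)^j\quad(j\ge3).$$
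For example, $t_3=4/3$ and $t_4=\frac{16}3(\zeta(3)-1)$. Let $\Pi_j$ be independent Poisson variables with means $\mu_j$, and set
$$W=\prod_{j\ge3}t_j^{\Pi_j}e^{-\mu_j(t_j-1)}.$$
Since $t_j-1=O(3^{-j})$, the partial products form a martingale bounded in every $L^k$. Let $X_j(G)$ be the number of $j$-cycles of $G$.

**Theorem 2.** *Let $G$ be a uniformly random primitive pairing on $n$ vertices, and let*
$$p_n=3\sqrt{2/\pi}\;e^{1/2-3\gamma}A^{-6}\,(3/2)^n\,n^{5/2}.$$
*Then $P(G)/p_n\to W$ in distribution and with all moments. In particular, the mean period is asymptotic to $p_n$. Moreover,*
$$\frac{P(G)}{p_n}-\prod_{j=3}^{L}t_j^{X_j(G)}e^{-\mu_j(t_j-1)}\longrightarrow0$$
*in probability, as $n\to\infty$ and then $L\to\infty$.*

This is the sampling by inverse symmetry factors used in [10]. The variable $\log W$ is nondegenerate and has all exponential moments, whereas a Gamma variable does not. By convergence of types, no affine normalisation of $\log P(G)$ tends to a Gamma law. So Conjecture 1 of [10] is false. The theorem also explains the correlation between periods and cycle counts observed in [3]: asymptotically, each triangle multiplies the period by $4/3$.

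### Method and conventions

We regard $P(G)$ as the partition function of spins on $S^4$, the geometry used by Lipatov. Sections 3–6 show that spin configurations far from the instanton contribute exponentially little. Section 7 computes the remaining contribution. Section 8 finishes with the idea of small subgraph conditioning [20, 15]. The use of Sobolev's inequality for large-order bounds follows the tradition of [18].

Throughout, $n$ is large, and $\mathbb P,\mathbb E$ refer to the uniform pairing, *without* conditioning on primitivity. We discard the null set of configurations with coinciding points. We use two standard results.

* **Cycle counts** [6]. Under $\mathbb P$, the $X_j$, $j\ge1$, converge jointly in law to the $\Pi_j$.
* **The sharp Sobolev inequality and its stability** [5], transported to $S^4$. Let $\sigma$ be the uniform probability measure and $\|\phi\|_{\mathcal H}^2=\int(\phi^2+\frac12|\nabla\phi|^2)\,d\sigma$. Then $\|\phi\|_{\mathcal H}^2-\|\phi\|_4^2\ge c\,\mathrm{dist}_{\mathcal H}(\phi,\mathcal M)^2$ for some $c>0$. Here $\mathcal M$ consists of the real multiples of the conformal factors $|g'|$ of Möbius maps $g$.

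## 2. The period as an integral over the sphere

Let $\mathbb S\subset\mathbb R^5$ be the unit sphere, and let
$$K(x,y)=\frac4{3|x-y|^2}.$$
On $L^2(\sigma)$ this is the operator $(1-\frac12\Delta)^{-1}$. Its eigenvalues are $\frac2{a(a+1)}=1,\frac13,\frac16,\dots$, with multiplicities $s(a)=1,5,14,\dots$. Thus $t_j=\operatorname{tr}K^j$.

For an edge $e=uv$ write $|x_e|=|x_u-x_v|$ and $K(x_e)=K(x_u,x_v)$. Define
$$d\mathsf m_G=\prod_eK(x_e)\,d\sigma^n,\qquad \mathcal C=\Big\{x\in\mathbb S^n:\Big|\sum_vx_v\Big|\le\sqrt n\Big\}.$$
The measure $\mathsf m_G$ is Möbius invariant because $G$ is 4-regular. We fix this symmetry using the conformal barycentre [13]. Let $V_5$ be the volume of the unit ball in $\mathbb R^5$.

**Lemma 3.** *There are functions $\omega\ge0$ on $\mathbb S^n$, supported in $\mathcal C$ and bounded uniformly in $n$, such that for primitive $G$*
$$P(G)=3\pi^2(3/2)^nn^{5/2}\,Y(G),\qquad Y(G):=\int\omega\,d\mathsf m_G .$$
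*If $x\in\mathcal C$ and $n^{-1}\sum x_vx_v^{\mathsf T}\to I/5$, then $\omega(x)\to(4/5)^5/V_5$.*

*Proof.* Normalise Haar measure on the Möbius group so that $g\mapsto g^{-1}(0)$ sends it to the volume of hyperbolic 5-space. Put $V(x)=\int1_{\mathcal C}(gx)\,dg$ and $\omega=1_{\mathcal C}/(n^{5/2}V)$.

Let $f$ be the sum of the Busemann functions of the points $x_v$. Then $V(x)$ is the volume of $\{|\nabla f|\le\sqrt n\}$. If $u_v$ denotes the unit tangent vector pointing to $x_v$, then
$$\nabla f=-\sum u_v,\qquad \operatorname{Hess}f=\sum(I-u_v\otimes u_v).$$
Near infinity the radial derivative of $f$ is at least $n-2-o(1)$. So $V<\infty$ and $f$ has a minimum. Since $0\le\operatorname{Hess}f\le nI$, we get $V\ge V_5n^{-5/2}$, and $\omega$ is bounded.

Under the last hypothesis of the lemma, $|\nabla f(0)|\le\sqrt n$ and $\operatorname{Hess}f=(\frac45+o(1))nI$ within distance $10n^{-1/2}$ of $0$. Beyond that distance, convexity gives $|\nabla f|>\sqrt n$. Hence $V\sim V_5(5/4)^5n^{-5/2}$.

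The group is unimodular. By Fubini, $\int\psi\,d\mathsf m_G$ therefore has the same value for all $\psi\ge0$ with $\int\psi(gx)\,dg\equiv1$. One such function is $n^{5/2}\omega$. Another is $I_0^{-1}\prod_{i<j\le3}|x_i-x_j|^4$. To compute $I_0$, use the upper half-space with the three points at $0$, a unit vector $\mathbf e$, and $\infty$, and introduce one Feynman parameter:
$$I_0=2^{12}\int\frac{z^7\,dz\,d^4w}{(z^2+|w|^2)^4(z^2+|w-\mathbf e|^2)^4}=2^{12}\,\frac{\pi^2}{12}\int_0^1t(1-t)\,dt=\frac{512\pi^2}9 .$$
Stereographic projection turns $(3/2)^n\mathsf m_G$ into $\prod_v\pi^{-2}d^4x_v\prod_e|x_e|^{-2}$. By invariance and the definition of $P$, the marginal of $(3/2)^n\mathsf m_G$ on three points is $P(G)(8/3)^3\prod_{i<j\le3}|x_i-x_j|^{-4}d\sigma^3$. So $(3/2)^nn^{5/2}Y=(8/3)^3P/I_0=P/(3\pi^2)$. ∎

Projecting $\sum x_v$ onto one of the points shows that
$$\text{if }x\in\mathcal C,\text{ then any }3n/4\text{ of its points have diameter at least }1/2.\tag{3}$$

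## 3. Power counting

This section is a version of the argument in [14].

Let $\Gamma$ be a connected graph with $m\ge2$ vertices. Each vertex carries four half-edges, some possibly unpaired. Put $\operatorname{ext}\Gamma=4m-2e(\Gamma)$, where $e(\Gamma)$ is the number of edges. Call $\Gamma$ *convergent* if $\operatorname{ext}\Gamma'\ge6$ for every connected $\Gamma'\subseteq\Gamma$ having an edge.

Given positions $x$, define the *depth* $d_e\ge0$ of an edge by $2^{-d_e}<|x_e|\le2^{1-d_e}$. A half-edge $h$ has the depth $d_h$ of its edge, or $0$ if it is unpaired. Put
$$d_v=\max_{h\text{ at }v}d_h,\qquad\Phi_v=\sum_{h\text{ at }v}(d_v-d_h),\qquad\Phi=\sum_v\Phi_v .$$
A spanning tree of the line graph uses each vertex of $\Gamma$ at most three times. Summing over the edges $ee'$ of such a tree gives
$$\sum|d_e-d_{e'}|\le3\Phi.\tag{4}$$

**Lemma 4.** *There is an absolute constant $C$ such that $\int2^{\Phi/6}\prod_eK(x_e)\,d\sigma^m\le C^m$ for convergent $\Gamma$, and $\int_{\mathcal C}2^{\Phi/6}d\mathsf m_G\le C^n$ for primitive $G$.*

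*Proof.* Fix the depths and integrate $\prod K$ along a spanning tree $\mathfrak T$ of maximal total depth. The result is at most $C^m2^E$, where
$$E=2\sum_ed_e-4\sum_{e\in\mathfrak T}d_e=\sum_{s\ge1}\sum_{\Gamma'}(4-\operatorname{ext}\Gamma').$$
Here $\Gamma'$ runs over the components formed by the edges of depth at least $s$. The equality holds because $\mathfrak T$ spans each of them. Counting pairs $(s,h)$ gives $\sum_s\sum_{\Gamma'}\operatorname{ext}\Gamma'=\Phi$.

If $\operatorname{ext}\Gamma'\ge6$, then $4-\operatorname{ext}\Gamma'\le-\frac13\operatorname{ext}\Gamma'$. So $E\le-\Phi/3$ in the convergent case. In the primitive case the only exceptions have at least $n-1$ vertices. By (3) they occur only for $2^s\le4n$, so $E\le-\Phi/3+4\log_2(4n)$.

It remains to sum $2^{-\Phi/6}$ over the depths. Once the depth of one edge is given, (4) bounds even the sum of $2^{-\Phi/12}$ by $C^m$. In the convergent case, an edge at a vertex with an unpaired half-edge has depth at most $\Phi$. In the primitive case, some edge has depth at most $\log_2(4n)$. ∎

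## 4. Three facts about random pairings

For any $t$ given pairs of half-edges,
$$\mathbb P(\text{all are edges})\le\prod_{i<t}(4n-2i-1)^{-1}\le(e/2n)^t.\tag{5}$$

Call $G$ *$(\alpha,\delta)$-solid* if every family of disjoint vertex sets $S_i$ with $|S_i|\le\delta n$ and $\sum|\partial S_i|\le\alpha n$ covers fewer than $\alpha n$ vertices. Call $G$ an *$(\alpha,\theta)$-expander* if $|\partial S|>\theta n$ whenever $\alpha n\le|S|\le(1-\alpha)n$.

**Lemma 5.**

(a) *For all $\alpha,c>0$ there is $\delta>0$ with $\mathbb P(G\text{ is not }(\alpha,\delta)\text{-solid})\le e^{-cn}$.*

(b) *For all $\alpha>0$ there is $\theta>0$ with $\mathbb P(G\text{ is not an }(\alpha,\theta)\text{-expander})\le e^{-\theta n}$.*

(c) *Suppose a random pairing contains any $t\le n/4$ given pairs with probability at most $(C/n)^t$. Then for some $\alpha>0$, the probability that it is simple and has a set with $2\le|S|\le\alpha n$ and $|\partial S|<6$ tends to $0$.*

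*Proof.* (a) Suppose such a family covers $u\ge\alpha n$ vertices. Then at least $3u/2$ edges lie inside its sets. Merge the sets into at most $2/\delta$ classes of size at most $2\delta n$. There are at most $2^n(2/\delta)^u$ choices of classes, and at most $16\delta un$ pairs of half-edges lie inside classes. By (5), the probability is at most $\sum_{u\ge\alpha n}2^n(2/\delta)^u(40\delta)^{3u/2}$. Take $\delta$ small.

(b) For $|S|=u$ and even $j$,
$$\mathbb P(|\partial S|=j)=\binom{4n}{4u}^{-1}\frac{2^j(2n)!}{j!\,(2u-j/2)!\,(2n-2u-j/2)!}.$$
Multiply by $\binom nu$. For $j\le\theta n$, Stirling's formula bounds the product by $\exp(-n[\mathsf H(u/n)-o_\theta(1)])$, where $\mathsf H$ is the binary entropy. Take $\theta$ small.

(c) Cuts have even size, so such a set of size $u$ spans at least $2u-2$ edges. Simplicity forces $u\ge4$, so it spans at least $t=\lceil3u/2\rceil$ edges. The expected number of these sets is at most
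$$\sum_{4\le u\le\alpha n}\binom nu\binom{8u^2}{t}(C/n)^t\le\sum_{4\le u\le\alpha n}\big(C'\sqrt{u/n}\big)^u,$$
which tends to $0$ for small $\alpha$. ∎

By (b) and (c), $\mathbb P(G\text{ is simple but not primitive})\to0$. Hence $\mathbb P(G\text{ is primitive})\to e^{-\mu_1-\mu_2}=e^{-15/4}$, in agreement with [8].

## 5. The model with a cutoff

Put $u(x,y)=(1+x\cdot y)/2=1-|x-y|^2/4$. Then $K=\frac13\sum_{i\ge0}u^i$. Define
$$K_J=\tfrac13\sum_{i<J}u^i=K(1-u^J).$$
Both $K_J$ and $K-K_J$ are positive semidefinite and diagonal in spherical harmonics. The kernel $K_J$ has finite rank and is pointwise at least $1/3$. Let $\mathsf m_{G,J}$ be $\mathsf m_G$ with $K$ replaced by $K_J$, and let $Z_J(G)$ be its total mass.

To treat $k$-th moments we use $k$ *replicas* $x=(x^1,\dots,x^k)$. Each vertex then has a position $x_v\in\mathbb S^k$. Let $\nu_x=n^{-1}\sum_v\delta_{x_v}$.

**Lemma 6.** *For polynomials $\phi$ on $\mathbb S^k$ we have $\|\phi\|_4\le\|\phi\|_{\mathcal H^{\otimes k}}$. If $\|\phi\|_{\mathcal H^{\otimes k}}\le1$ and $\|\phi\|_4\to1$ along a sequence, then the $L^4$ distance from $\phi$ to the set of functions $\pm|g_1'|\otimes\dots\otimes|g_k'|$ tends to $0$.*

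*Proof.* The case $k=1$ is the cited Sobolev theorem, and we use induction on $k$. Normalise $\phi$ and take a singular value decomposition $\phi=\sum c_i\,\psi_i\otimes\psi_i'$ in $\mathcal H\otimes\mathcal H^{\otimes(k-1)}$, with $\sum c_i^2=1$ and $c_1$ largest. For $i\ne j$,
$$16\int\psi_i^2\psi_j^2\le\int\big((\psi_i+\psi_j)^4+(\psi_i-\psi_j)^4\big)\le8.$$
The induction hypothesis, applied in the last $k-1$ variables, gives
$$\|\phi\|_4^4\le\int\Big(\sum c_i^2\psi_i^2\Big)^2d\sigma\le\tfrac12\Big(1+\sum c_i^4\Big)\le\tfrac12(1+c_1^2).$$
This proves the inequality. If $\|\phi\|_4\to1$, then $c_1\to1$. Hence $\phi-\psi_1\otimes\psi_1'\to0$ in $L^4$, and the $L^4$ norms of both factors tend to $1$. Apply the induction hypothesis to each factor. ∎

**Proposition 7.** (a) *$\mathbb E\,Z_J(G)^k\le n^{C(J,k)}$.*

(b) *Let $\mathcal U$ be a weak neighbourhood of $\sigma^k$. There are $c,\eta_0>0$, independent of $J$, such that the set*
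$$\mathcal B=\Big\{x:\ \nu_x\notin\mathcal U,\ \ \Big|\sum_vx^a_v\Big|\le\eta_0n\text{ for all }a\Big\}$$
*satisfies $\mathbb E\,\mathsf m_{G,J}^{\otimes k}(\mathcal B)\le n^{C(J,k)}e^{-cn}$.*

*Proof.* Write the Gaussian field $\phi$ with covariance $K_J^{\otimes k}$ as a linear function of a finite standard Gaussian vector $z$. Since $K_J\le K$ as operators, $\|\phi\|_{\mathcal H^{\otimes k}}\le|z|$. Wick's formula gives
$$\mathbb E\prod_eK_J^{\otimes k}(x_e)=\frac{\mathbb E_z\prod_v\phi(x_v)^4}{(4n-1)!!}.$$
Also $\mathbb E_z|z|^{4n}\le n^C(4n-1)!!$. In polar coordinates we therefore obtain, for every measurable $\mathcal B$,
$$\mathbb E\,\mathsf m^{\otimes k}_{G,J}(\mathcal B)\le n^C\sup_{\|\phi\|_{\mathcal H^{\otimes k}}\le1}\|\phi\|_4^{4n}\,\pi_\phi^{\otimes n}(\mathcal B),\qquad\pi_\phi=\frac{\phi^4\sigma^k}{\|\phi\|_4^4},$$
with the supremum over nonzero polynomials. Lemma 6 now gives (a).

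For (b), fields with $\|\phi\|_4\le1-\kappa$ contribute exponentially little. For small $\kappa$, Lemma 6 says that every other $\pi_\phi$ is close in total variation to a product of Möbius images of $\sigma$.

A Möbius image of $\sigma$ has density proportional to $(1-w\cdot x)^{-4}$ with $|w|<1$. The length of its mean increases strictly with $|w|$, so a small mean forces it to be close to $\sigma$. Thus, for small $\kappa$ and $\eta_0$, either some marginal of $\pi_\phi$ has mean of length at least $2\eta_0$, or $\pi_\phi$ is as close to $\sigma^k$ as we wish. In both cases Hoeffding's inequality, applied to finitely many fixed test functions, gives $\pi_\phi^{\otimes n}(\mathcal B)\le Ce^{-cn}$. ∎

## 6. Removing the cutoff at exponential order

A configuration may concentrate at several very different scales. We cut it into pieces and enlarge each piece conformally.

**Proposition 8.** *Given $\Lambda,\eta>0$, there is $\alpha>0$ such that for every $\delta>0$ there are $J$ and $\ell>0$ with the following property for large $n$. Let $G$ be primitive and $(\alpha,\delta)$-solid. Then $\{x\in\mathcal C:\Phi\le\Lambda n\}$ is covered by at most $e^{\eta n}$ measurable sets $\mathcal D$, each associated with an edge set $F$ of size at most $\eta n$, such that:*

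1. *$\mathsf m_G(\mathcal D)\le e^{\eta n}Z_J(G)$.*
2. *Suppose $G-F$ has a component $B$ with at least $3n/4$ vertices. Then the marginal of $\mathsf m_G|_{\mathcal D}$ on $x_B=(x_v)_{v\in B}$ is at most $e^{\eta n}$ times that of $\mathsf m_{G,J}$. On $\mathcal D$, all edges meeting $B$ have length at least $\ell$.*

*Proof.* **Step 1: decomposition.** Given $x$, we partition the vertices into connected *blocks*. Blocks with at least two vertices are called *bubbles*. Let $F$ be the set of edges between blocks, and let $b=\sum_{\text{bubbles}}|\partial B|$. We will find a power of two $M$, with $2\le M\le M_0(\Lambda,\alpha,\delta)$, such that
$$|F|\le3\alpha n,\qquad b\log_2M\le\alpha n,\qquad\operatorname{diam}x_B\le M|x_e|\ \text{ whenever $e$ meets a bubble $B$}.\tag{6}$$

Shift the dyadic grids of $\mathbb R^5$ by a uniform vector in $[0,1]^5$. The cubes of side $2^{-s}$, $s\ge0$, that meet $\mathbb S$ form a tree once we add a root at level $-1$. Let $Q_v$ be the cube of level $d_v$ containing $x_v$. For $e=uv$, let $\pi_e$ be the tree path from $Q_u$ to $Q_v$.

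The grid of level $s\le d_e$ separates $x_u$ from $x_v$ with probability at most $10\cdot2^{s-d_e}$. So the expected length of $\pi_e$ is at most $(d_u-d_e)+(d_v-d_e)+40$. Fix a shift with $\sum_e|\pi_e|\le\Lambda'n$, where $\Lambda'=\Lambda+80$.

Let $L=\lceil2\Lambda'/\alpha\rceil$. Delete the tree edges in one residue class of levels modulo $L$, chosen so that at most $\alpha n/2$ paths are cut. The resulting pieces have diameter at most $2L$. Group the vertices $v$ by the piece containing $Q_v$. By solidity, all but $\alpha n$ vertices lie in pieces holding more than $\delta n$ vertices. There are at most $1/\delta$ such pieces.

Let $\mathcal S_r$ be the $r$-neighbourhood of the union of these pieces in the original tree. Its components have diameter at most $m_r=\lceil(2L+2r+1)/\delta\rceil$. Let $c_r$ count the paths meeting both $\mathcal S_r$ and its complement. Then $\sum_rc_r\le\Lambda'n$, whereas $\sum_r1/(m_r+2)=\infty$. So some $r\le r_0(\Lambda,\alpha,\delta)$ satisfies $2c_r(m_r+2)\le\alpha n$.

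Take as blocks the components of the spanning subgraph with edge set $\{e:\pi_e\subset\mathcal S_r\}$. The cubes of a bubble lie in one component of $\mathcal S_r$. An edge of $F$ is either counted by $c_r$ or has both its cubes outside $\mathcal S_r$. Hence $|F|\le c_r+2\alpha n$ and $b\le2c_r$.

Suppose the component containing a bubble $B$ has its top at level $s$. Then $\operatorname{diam}x_B\le4\cdot2^{-s}$, and all edges meeting $B$ are longer than $2^{-s-m_r}$. This proves (6) with $M=2^{m_r+2}$.

**Step 2: counting.** For each bubble $B$, let $e_B$ be its first edge in a fixed ordering. Specify $F$, $M$, and the depths of the edges in $F\cup\{e_B\}_B$. Let $\mathcal D$ be the set of $x\in\mathcal C$ with $\Phi\le\Lambda n$ that have these depths and satisfy (6).

At most $6\alpha n+1$ depths are specified, each of size $O(n)$. Order them along a tour of a spanning tree of the line graph. By (4), their total variation is at most $6\Lambda n$. So for large $n$ the number of nonempty sets $\mathcal D$ is at most $e^{o_\alpha(1)n}$, where $o_\alpha(1)\to0$ as $\alpha\to0$, independently of $\delta$.

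**Step 3: integration.** If $F$ is empty, then (3) and (6) bound all edge lengths below by $1/(2M_0)$, and the conclusions hold for large $J$. So assume $F\neq\emptyset$. Then $|\partial B|\ge4$ for every block, with equality for singletons.

Choose an anchor vertex in each block, with position $o_B$. For a bubble put $\rho_B=\min(2,M2^{1-d_{e_B}})$. By (6),
$$\operatorname{diam}x_B\le\rho_B\le2M^2|x_e|\qquad\text{for every $e$ meeting $B$}.\tag{7}$$
If $\rho_B<1/2$, let $g$ be the conformal dilation by $1/\rho_B$ about $o_B$. Otherwise let $g$ be the identity. In both cases $C^{-1}\le\rho_B|g'|\le C$ within distance $\rho_B$ of $o_B$.

By (7), $g$ makes every edge inside $B$ longer than $1/(2CM_0^2)$. Choose $J$ so that $K\le e^\alpha K_J$ at such distances. Substituting $gx_v$ for the non-anchor variables produces the factor
$$|g'(o_B)|^4\prod_{v\in B}|g'(x_v)|^{\deg_Bv-4}.$$
So the integral of $\prod_{e\subset B}K(x_e)$ over these variables is at most
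$$C^{|\partial B|+4}\,\rho_B^{|\partial B|-4}\,e^{\alpha e(B)}Z_J(B),$$
independently of $o_B$. Here $Z_J(B)$ is the cutoff integral of the subgraph induced on $B$. If $D_B$ is the largest depth in $\partial B$, then (7) gives $\rho_B\le4M^22^{-D_B}$.

For $e\in F$ use $K(x_e)\le C4^{d_e}$. The anchors of the two blocks joined by $e$ are within $(1+2M)2^{1-d_e}$ of each other, and within $2^{1-d_e}$ if both blocks are singletons. Contract the blocks, and integrate the anchors along a spanning tree $\mathfrak T\subset F$ of maximal total depth. This gives
$$\mathsf m_G(\mathcal D)\le C^{|F|}M^{6b}e^{2\alpha n}\,2^E\prod_BZ_J(B),$$
$$E=2\sum_Fd_e-4\sum_{\mathfrak T}d_e-\sum_B(|\partial B|-4)D_B .$$

As in Lemma 4, $E$ is a sum over levels $s\ge1$ and over the components $\Gamma'$ formed in the contracted graph by edges of depth at least $s$. The summand is
$$4-\Big(\sum_{B\in\Gamma'}|\partial B|-2e(\Gamma')\Big).$$
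The bracket is at least the number of edges of $G$ leaving the union of the blocks in $\Gamma'$. So the summand is nonpositive unless $\Gamma'$ contains every block. In that case it is at most $4$, and (3) and (6) force $2^s\le8nM$. Hence $2^E\le(8nM)^4$.

Finally, $K_J\ge1/3$ gives $\prod_BZ_J(B)\le3^{|F|}Z_J(G)$. By (6), the total loss is $e^{O(\alpha)n}$ with an absolute implied constant. This proves (1) of the proposition for small $\alpha$.

For (2), a block with at least $3n/4$ vertices has $\rho_B\ge1/2$ by (3), so it was not moved. Root $\mathfrak T$ at this block and run the same estimate without integrating $x_B$. By (3) and (6), we may take $\ell=1/(2M_0)$. ∎

Call sets $\mathcal B_G\subset\mathcal C^k$ *negligible* if $\mathbb E[1_{\rm prim}\mathsf m_G^{\otimes k}(\mathcal B_G)]$ decays exponentially in $n$.

**Proposition 9.** *Let $k\ge1$.*

(a) *$\mathbb E[1_{\rm prim}\mathsf m_G(\mathcal C)^k]\le e^{o(n)}$.*

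(b) *For every weak neighbourhood $\mathcal U$ of $\sigma^k$, the set $\{\nu_x\notin\mathcal U\}$ is negligible.*

(c) *For every $\delta_1>0$ there is $\ell>0$ such that the set where some replica has more than $\delta_1n$ edges shorter than $\ell$ is negligible.*

*Proof.* By Lemma 4, $\mathsf m_G(\mathcal C)\le C^n$, and for large $\Lambda$ the set where some replica has $\Phi>\Lambda n$ is negligible. Given $\eta$, take $\alpha$ from Proposition 8. By Lemma 5(a), we can choose $\delta$ so that non-solid graphs contribute negligibly. What remains in (a) is at most $e^{2k\eta n}\,\mathbb EZ_J^k$. Since $\eta$ is arbitrary, Proposition 7(a) proves (a).

Next fix a small $\alpha'>0$ and take $\theta$ from Lemma 5(b). By Cauchy–Schwarz and (a) for $2k$, graphs that are not $(\alpha',\theta)$-expanders contribute negligibly.

Take $\eta<\theta$. In an expander, $G-F$ has a component with at least $(1-\alpha')n$ vertices, since otherwise a union of components would violate expansion. At most $2\alpha'n$ edges miss this component. Part (2) of Proposition 8 therefore gives (c).

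For (b), choose a smaller neighbourhood $\mathcal U'$, let $\mathcal B,c,\eta_0$ be as in Proposition 7(b) for $\mathcal U'$, and then choose $\alpha'$ small. We can do this so that if $x\in\mathcal C^k$ and $\nu_x\notin\mathcal U$, then every change of at most $\alpha'n$ points in each replica gives a configuration in $\mathcal B$. Apply part (2) of Proposition 8 to each replica. The remaining contribution is at most
$$e^{2k\eta n}\,\mathbb E\,\mathsf m_{G,J}^{\otimes k}(\mathcal B)\le n^Ce^{(2k\eta-c)n}.$$
Because $c$ does not depend on $J$, we may take $\eta<c/(4k)$. ∎

## 7. The exact asymptotics

Define
$$\mathsf e(y)=(1-y)^{-1/2}e^{-y/2-y^2/4}=\exp\sum_{j\ge3}\frac{y^j}{2j},$$
$$D=\prod_{a\ge3}\mathsf e\Big(\frac6{a(a+1)}\Big)^{s(a)},\qquad y_0=\Big(\frac6{5\pi}\Big)^{5/2}e^{-15/4}D.$$

**Proposition 10.** *For every integer $k\ge0$ and every bounded function $F$ of finitely many of $X_3,X_4,\dots$,*
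$$\mathbb E[1_{\rm prim}Y^kF(X)]\to e^{-15/4}\,y_0^k\;\mathbb E[W^kF(\Pi)].$$

The case $k=0$ follows from Section 4 and the Poisson limit. Fix $k\ge1$ for the rest of this section. Lemma 11 will fix a constant $\delta_0\le0.002$ depending only on $k$. After that, $J$ is a sufficiently large constant.

### 7.1 Red and black edges

Write $\mathbf K=K^{\otimes k}=\mathbf K_J+R$, where $\mathbf K_J=K_J^{\otimes k}$. Expanding $\prod_e\mathbf K(x_e)$ colours each edge *black* (factor $\mathbf K_J$) or *red* (factor $R\ge0$). Let $H$ be the red subgraph. Its components with at least one edge are called *clusters*.

Put $\varepsilon=\int R(x,y)\,d\sigma^k(y)$ and $q=1-\varepsilon$. Then $\varepsilon\to0$ as $J\to\infty$, and we assume $\varepsilon<\delta_0/4$. Write
$$\mathbf B=\mathbf K_J/q=1+\sum_{i=1}^rb_i\,f_i\otimes f_i,\qquad b_i>0,$$
where the $f_i$ are orthonormal, nonconstant products of spherical harmonics. On $f_i$, the operator $R$ has an eigenvalue $\varepsilon_i\in[0,\varepsilon]$, and $\mathbf K$ has the eigenvalue $\lambda_i=\varepsilon_i+qb_i$.

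The $5k$ coordinate functions, multiplied by $\sqrt5$, have $\lambda_i=1/3$. We call them the *zero modes*. All other $\lambda_i$ are at most $1/6$.

For a convergent cluster $\Gamma$ with $m$ vertices, let $w(\Gamma)=\int\prod_{e\in\Gamma}R(x_e)\,d\sigma^{km}$. We claim that
$$w(\Gamma)\le C^m\vartheta^{\operatorname{ext}\Gamma},\qquad\text{where $C=C(k)$ and $\vartheta\to0$ as $J\to\infty$}.\tag{8}$$
At least $\frac14\operatorname{ext}\Gamma$ vertices $v$ have an unpaired half-edge. Choose an edge at each of them; no edge is chosen more than twice. Fix a large $d$. If the chosen edge has depth greater than $d$ in some replica, then $\Phi_v>d$ in that replica. Otherwise $R/\mathbf K\le k(1-4^{-d-1})^J$ on that edge. Taking first $d$ and then $J$ large gives $\prod_eR/\mathbf K\le\vartheta^{\operatorname{ext}\Gamma}\prod_a2^{\Phi(x^a)/6}$. Now Lemma 4 gives (8).

Define a probability law $\mathbb Q$ in three stages.

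1. Colour the edges of a uniform pairing red independently with probability $\varepsilon$, and keep only $H$.
2. Place the components of $H$ independently. A convergent cluster has density $\prod R/w(\Gamma)$. All other vertices are independent and uniform.
3. Pair the $2M=4n-2e(H)$ remaining half-edges, with probability proportional to $\prod\mathbf B(x_e)$.

By rotation invariance, each $x_v$ is uniform given $H$.

Let $\Psi(H,x)$ be the uniform average of $\prod\mathbf B(x_e)$ over all black pairings. Let $\hat w(H)=\prod_\Gamma w(\Gamma)\varepsilon^{-e(\Gamma)}$ if all clusters are convergent, and $\hat w(H)=0$ otherwise. On the event that all clusters are convergent, the measure
$$\mathbb E\sum_{\text{colourings}}\prod_{\rm red}R\prod_{\rm black}\mathbf K_J\;d\sigma^{kn}\quad\text{has density $\hat w\Psi$ with respect to }\mathbb Q.\tag{9}$$

Let $\mathcal F$ be the $L^2$ unit sphere in the span of the $f_i$. Let $\mathcal U$ be the set of probability measures $\nu$ with $|\nu(f)|\,\|f\|_\infty<0.001$ and $\nu(f^2)<1.001$ for all $f\in\mathcal F$. Define
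$$\mathcal G=\{e(H)\le\delta_0n,\ \nu_x\in\mathcal U\},\qquad\Omega=1_{\mathcal G}\,\hat w\,\Psi\prod_{a=1}^k\omega(x^a).$$
Then
$$\mathbb E[1_{\rm prim}Y^kF]=\mathbb E_{\mathbb Q}[1_{\rm prim}\Omega F]+o(1).\tag{10}$$

To prove (10), use Proposition 9(b), and Proposition 9(c) with $\delta_1=\delta_0/(4k)$. Take $J$ so large that $R/\mathbf K\le\delta_0/8$ when all $k$ lengths are at least $\ell$. Given $G$ and $x$, the expansion colours the edges red independently with probabilities $R/\mathbf K$. Outside a negligible set, the expected number of red edges is at most $\delta_0n/2$. By Hoeffding's inequality and Proposition 9(a), we may discard the colourings with $e(H)>\delta_0n$. For primitive $G$ all remaining clusters are convergent, so (9) applies.

### 7.2 Uniform integrability

There are at most $\binom nm\binom{8m^2}t$ possible clusters with $m$ vertices and $t$ edges, where $m-1\le t\le2m$. By (5), the expected number that are contained in $H$ is at most
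$$\binom nm\binom{8m^2}t\Big(\frac{e\varepsilon}{2n}\Big)^t\le C^m\varepsilon^t(m/n)^{t-m}.\tag{11}$$

Choose $p\in(1,1.01]$ with $\varepsilon^{1-p}\le2$. Let $\mathbb Q'$ be the measure with density $1_{e(H)\le\delta_0n}\hat w^p$ with respect to $\mathbb Q$.

**Lemma 11.** *For small $\delta_0$ and large $J$ the following holds. If $\int\psi\,d\sigma^k=0$, $\|\psi\|_\infty\le10^4$, and the numbers $c_v\in[0,4]$ depend only on $H$, then*
$$\int\exp\Big(\sum_{v\text{ in clusters}}c_v\psi(x_v)\Big)d\mathbb Q'\le C\exp\big(10^{-4}n\|\psi\|_2^2\big).$$

*Proof.* The constants in this proof do not depend on $J$. Condition on $H$, and consider a cluster with $m$ vertices and $c=\sum c_v\le4m$. By Hölder's inequality, the mean of its exponential is at most $\int e^{c\psi}\le1+C^m\|\psi\|_2^2$.

Including its weight, the cluster therefore contributes at most $1+z(\Gamma)$. For trees, which have $w(\Gamma)=\varepsilon^{e(\Gamma)}$, we take $z(\Gamma)=C^m\|\psi\|_2^2$. For other clusters we take $z(\Gamma)=C^m(w(\Gamma)\varepsilon^{-e(\Gamma)})^p$. Expand $\prod(1+z(\Gamma))$ and use (5). The integral is then at most
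$$\exp\sum_\Gamma\Big(\frac{e\varepsilon}{2n}\Big)^{e(\Gamma)}z(\Gamma),$$
where $\Gamma$ runs over all possible convergent clusters with at most $\delta_0n$ edges.

By (11), trees contribute at most $n\|\psi\|_2^2\sum_{m\ge2}C^m\varepsilon^{m-1}$ to the sum. This is at most $10^{-4}n\|\psi\|_2^2$ for large $J$.

For the other clusters put $j=t-m\ge0$ and $l=\operatorname{ext}\Gamma$. Then $m=j+l/2$ and $m\le2\delta_0n$. By (8), (11) and the choice of $p$, they contribute at most $\sum_{j,l\ge0}(C\delta_0)^j(C\vartheta)^l$. This is at most $4$ for small $\delta_0$ and large $J$. ∎

Let $x_h$ be the position of the vertex of a half-edge $h$. Define vectors in $\mathbb R^r$ by
$$\xi_i=\frac1{\sqrt{2M}}\sum_{h\text{ black}}f_i(x_h),\qquad\zeta_i=\frac1{\sqrt n}\sum_vf_i(x_v),\qquad\chi_i=\frac1{\sqrt n}\sum_{h\text{ red}}f_i(x_h).$$
Let $\Sigma_{ij}=(2M)^{-1}\sum_{h\text{ black}}f_i(x_h)f_j(x_h)$. Put $a_i=1$ for the zero modes and $a_i=0.22$ otherwise. The next lemma is deterministic and holds for any $2M$ points.

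**Lemma 12.** (a) *If $\Sigma\le1.01\,I$, then $\Psi\le C\exp(\frac12\sum a_i\xi_i^2)$.*

(b) *If $M\to\infty$, $\Sigma\to I$ and $\xi$ stays bounded, then*
$$\Psi\sim\prod_i(1+b_i)^{-1/2}\exp\frac{b_i\xi_i^2}{2(1+b_i)}.$$

*Proof.* Let $\phi=z_0+\sum\sqrt{b_i}\,z_if_i$, with independent standard Gaussians $z_0$ and $z'=(z_1,\dots,z_r)$. By Wick's formula,
$$\Psi=\tilde{\mathbb E}\prod_h\frac{\phi(x_h)}{z_0},$$
where $\tilde{\mathbb E}$ reweights the Gaussian law by $z_0^{2M}/(2M-1)!!$. Under this law $z_0^2/(2M)\to1$ in probability.

Put $\kappa=0.95$. We have $b_i\le0.334$ for zero modes and $b_i\le0.167$ otherwise, so $b_i/a_i+1.01b_i\le\kappa$. Bounding each cross term by a sum of two squares gives
$$\frac1{2M}\sum_h\phi(x_h)^2\le z_0^2\Big(1+\frac{\sum a_i\xi_i^2}{2M}\Big)+\kappa|z'|^2.$$
By the inequality of arithmetic and geometric means,
$$\Big|\prod_h\frac{\phi(x_h)}{z_0}\Big|\le e^{\frac12\sum a_i\xi_i^2}\,U_M,\qquad U_M=\big(1+\kappa|z'|^2/z_0^2\big)^M.$$
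Moreover,
$$\tilde{\mathbb E}U_M=\frac{[y^M](1-y)^{-1/2}(1-\kappa y)^{-r/2}}{[y^M](1-y)^{-1/2}}\to(1-\kappa)^{-r/2}.$$
This proves (a).

The variables $U_M$ converge in law to $e^{\kappa|z'|^2/2}$, whose mean is $(1-\kappa)^{-r/2}$. So they are uniformly integrable. Under the hypotheses of (b), Taylor expansion shows that the product equals $\exp(\pm\sum\sqrt{b_i}z_i\xi_i-\frac12\sum b_iz_i^2)+o(1)$ in probability, with the sign of $z_0$. Integrating over $z'$ gives (b). ∎

**Lemma 13.** $\limsup_n\mathbb E_{\mathbb Q}\Omega^p<\infty$.

*Proof.* We have $\xi=\sqrt{n/(2M)}\,(4\zeta-\chi)$. On $\mathcal G$, $n/(2M)\le0.2505$ and $\Sigma\le1.01I$. On $\mathcal C^k$, the zero-mode components of $\zeta$ are bounded. Using $(4\zeta_i-\chi_i)^2\le16.64\,\zeta_i^2+26\chi_i^2$ for the other modes, Lemma 12(a) gives
$$\Omega\le C\,1_{\mathcal G}\,\hat w\,\exp(0.46|\zeta|^2+|\chi|^2).$$
Fix $f\in\mathcal F$ and $t>0$, and put $s=t/\sqrt n$.

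If $\sum_vf(x_v)\ge sn$ can occur on $\mathcal G$, then $\|sf\|_\infty\le0.001$. Each vertex outside the clusters contributes a factor $\int e^{sf}\le e^{0.501s^2}$. Lemma 11 with $\psi=sf$ and Markov's inequality give
$$\mathbb Q'\Big(\mathcal G,\ \sum_vf(x_v)\ge sn\Big)\le Ce^{-0.49t^2}.$$

For the red half-edges we truncate $f$. Let $\tilde f$ be $f\,1_{|f|\le20/s}$ minus its mean, which has modulus at most $s/20$. On $\mathcal G$ we have $\nu_x(f^2)<1.001$, so $\sum_{h\text{ red}}|f-\tilde f|(x_h)\le sn/2$. The function $\psi=250s\tilde f$ satisfies $\|\psi\|_\infty\le10^4$ and $\|\psi\|_2\le250s$. Lemma 11, with $c_v$ the red degree of $v$, gives
$$\mathbb Q'\Big(\mathcal G,\ \sum_{h\text{ red}}f(x_h)\ge sn\Big)\le Ce^{-125t^2+6.25t^2}.$$

A fine finite net in $\mathcal F$ now yields $\mathbb Q'(\mathcal G,|\zeta|\ge t)\le Ce^{-0.48t^2}$ and $\mathbb Q'(\mathcal G,|\chi|\ge t)\le Ce^{-100t^2}$. Apply Hölder's inequality with exponents $1.02$ and $51$, noting that $0.46\cdot1.02\,p<0.48$ and $51p<100$. ∎

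### 7.3 Limits in law under $\mathbb Q$

**Red cycles.** By (11), with probability tending to one all clusters have $O(\log n)$ vertices and at most one cycle. The total size of the clusters with a cycle is bounded in probability. The numbers of red $j$-cycles converge to independent Poisson variables with means $\mu_j\varepsilon^j$.

A cluster with a single cycle, of length $j$, is convergent exactly when $j\ge3$. Its factor in $\hat w$ is then $\varepsilon^{-j}\operatorname{tr}R^j$.

**Laws of large numbers.** The red components of two uniformly chosen vertices converge to independent percolation clusters of the 4-regular tree. By (11), their sizes have uniform exponential tails. On a tree cluster, the positions form a Markov chain with kernel $R/\varepsilon$. Chebyshev's inequality therefore gives the following limits in probability.

First, $2M/(4n)\to q$, $\nu_x\to\sigma^k$ and $\Sigma\to I$. In particular $\mathbb Q(\mathcal G)\to1$.

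Second, define a *passage of length $l\ge0$* to be an ordered pair $(h,h')$ of distinct black half-edges, together with a red path of $l$ edges between their vertices. Then, weakly,
$$\frac1{2M}\sum_{\text{passages of length }l}\delta_{(x_h,x_{h'})}\to3^{l+1}q\,\sigma^k(dx)R^l(x,dy).\tag{12}$$

**Gaussian limit.** Given $H$, the vector $(\xi,\zeta)$ is a sum of independent centred contributions of size $O(n^{-1/2}\log n)$. In a tree cluster, $f_i(x_u)f_j(x_v)$ has mean $\delta_{ij}(\varepsilon_i/\varepsilon)^{\operatorname{dist}(u,v)}$. Sum over red paths as in (12) and apply Lindeberg's theorem. Conditionally on $H$, the pairs $(\xi_i,\zeta_i)$ converge to independent centred Gaussian pairs with
$$v_i:=\operatorname{Var}\xi_i=1+\frac{3q}{1-3\varepsilon_i},\qquad c_i:=\operatorname{Cov}(\xi_i,\zeta_i)=\frac{2\sqrt q}{1-3\varepsilon_i}.\tag{13}$$

**Cycles containing a black edge.** The kernel $\mathbf B$ is bounded above and below by positive constants. So exchanging the partners of two black half-edges changes the weight by a bounded factor. Suppose $e(H)\le\delta_0n$, and condition on $H$, $x$ and at most $n/4$ black edges. Any further given pair is then an edge with probability at most $C/n$. Together with (5) this gives
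$$\mathbb Q(e(H)\le\delta_0n,\ t\text{ given pairs are edges})\le(C/n)^t\qquad(t\le n/4).\tag{14}$$

Now fix $t$ and suppose that $\xi$ is bounded and $\Sigma\to I$. By Lemma 12(b), deleting $2t$ black half-edges changes $\Psi$ by a factor $1+o(1)$, uniformly. Given $(H,x)$, any $t$ disjoint black pairs are therefore edges with probability $(1+o(1))(2M)^{-t}\prod\mathbf B(x_e)$.

A $j$-cycle with $t\ge1$ black edges is described in $2t$ ways as a sequence of $t$ passages of total length $j-t$. By (12), the conditional mean number of $j$-cycles containing a black edge tends in probability to
$$\sum_{t=1}^j\frac{3^j}{2t}\binom{j-1}{t-1}\operatorname{tr}(\mathbf K_J^tR^{j-t})=\mu_j\operatorname{tr}(\mathbf K^j-R^j).\tag{15}$$
This is finite also for $j=1,2$, because $\mathbf K^j-R^j$ has finite rank.

The same computation gives products of the numbers (15) for all joint factorial moments. Indeed, tuples of passages sharing a vertex form a fraction $O(1/n)$ of all tuples. Tuples of distinct cycles that are not vertex-disjoint have more edges than vertices, so their expected number is $O(1/n)$ by (14). Conditionally on $(H,x)$, these cycle counts thus converge to independent Poisson variables with the means (15).

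Since each conditional limit is nonrandom, the red cycle counts, the vector $(\xi,\zeta)$ and the other cycle counts are asymptotically independent.

### 7.4 Replacing "primitive" by "simple"

We show that
$$\mathbb E_{\mathbb Q}[\Omega\,1_{\text{simple, not primitive}}]\to0.\tag{16}$$
By (14), the bound in Lemma 5(c) applies on $\mathcal G$. With Lemma 13, this handles violating sets of size at most $\alpha n$, for some $\alpha>0$. It remains to treat the event $\mathcal N$ that $G$ is not an $(\alpha,\theta)$-expander, with $\theta$ from Lemma 5(b).

For $J'>J$ put $R'=\mathbf K_{J'}-\mathbf K_J$. The series in $u$ show that $1\le R/R'\le3^k\mathbf K$. By dominated convergence, $\iint R\log(R/R')\to0$ as $J'\to\infty$.

Let $\mathcal T$ be the event $\sum_{e\text{ red}}\log(R/R')(x_e)\le\theta n/4$. Edges of tree clusters have endpoint density $R/\varepsilon$, and the contribution of the other clusters is bounded in probability. By Markov's inequality, $\limsup_n\mathbb Q(\mathcal T^c)\to0$ as $J'\to\infty$. By Lemma 13, the same holds for $\limsup_n\mathbb E_{\mathbb Q}[\Omega1_{\mathcal T^c}]$.

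On $\mathcal T$, replace $R$ by $R'$ in (9) and sum over the colourings. Cauchy–Schwarz and Proposition 7(a) give
$$\mathbb E_{\mathbb Q}[\Omega1_{\mathcal T\cap\mathcal N}]\le Ce^{\theta n/4}\,\mathbb E[1_{\mathcal N}Z_{J'}^k]\le n^{C}e^{-\theta n/4}.$$
This proves (16).

### 7.5 Proof of Proposition 10

By (10), (16) and Lemma 13, we may compute the limit from the laws found in §7.3.

**The Gaussian factor.** We use Lemma 12(b) and (13). A mode other than a zero mode contributes
$$(1+b_i-b_iv_i)^{-1/2}=\Big(\frac{1-3\varepsilon_i}{1-3\lambda_i}\Big)^{1/2}.$$

For a zero mode, $1-3\varepsilon_i=3qb_i$ and so $v_i=1+1/b_i$. The exponential in Lemma 12(b) then cancels the Gaussian density of $\xi_i$ exactly, leaving $(2\pi v_i)^{-1/2}d\xi_i$. Now $\zeta_i$ equals $(c_i/v_i)\xi_i$ plus independent noise. So the weighted law of $\zeta_i$ is Lebesgue measure times
$$(1+b_i)^{-1/2}(2\pi v_i)^{-1/2}\frac{v_i}{c_i}=\Big(\frac{3(1-3\varepsilon_i)}{8\pi}\Big)^{1/2}.$$
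By Lemma 3, each factor $\omega(x^a)$ restricts five of these variables to a ball of radius $\sqrt5$, with weight $(4/5)^5/V_5$. Each replica therefore contributes
$$(4/5)^5\,5^{5/2}\Big(\frac3{8\pi}\Big)^{5/2}=\Big(\frac6{5\pi}\Big)^{5/2},$$
and each zero mode leaves a further factor $(1-3\varepsilon_i)^{1/2}$.

**The cycle factor.** The weight $\hat w\,1_{\rm simple}$ has limiting mean
$$\exp\Big(\sum_{j\ge3}\mu_j\operatorname{tr}R^j-\sum_{j\ge1}\mu_j\varepsilon^j-\sum_{j=1,2}\mu_j\operatorname{tr}(\mathbf K^j-R^j)\Big).$$
After reweighting, the total cycle counts $X_j$, $j\ge3$, are independent Poisson variables $\Pi_j^{(k)}$ with means
$$\mu_j\operatorname{tr}R^j+\mu_j\operatorname{tr}(\mathbf K^j-R^j)=\mu_jt_j^k .$$

**The product.** Combine the two factors one eigenfunction at a time. All dependence on $J$ cancels. The constant eigenfunction gives $e^{-15/4}$. Each zero mode gives $e^{-3/4}$. Every other eigenfunction of $\mathbf K$, with eigenvalue $\lambda$, gives $\mathsf e(3\lambda)$; this includes those in the kernel of $\mathbf K_J$. The limit is thus
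$$e^{-15/4}\Big[\Big(\frac6{5\pi}\Big)^{5/2}e^{-15/4}\Big]^k\exp\Big(\sum_{j\ge3}\mu_j(t_j^k-1-5k3^{-j})\Big)\,\mathbb EF(\Pi^{(k)}).$$
On the other hand, $\log D=\sum_{j\ge3}\mu_j(t_j-1-5\cdot3^{-j})$ and
$$\mathbb E[W^kF(\Pi)]=\exp\Big(\sum_{j\ge3}\mu_j\big(t_j^k-1-k(t_j-1)\big)\Big)\,\mathbb EF(\Pi^{(k)}).$$
This proves Proposition 10. ∎

## 8. Proofs of the theorems

### Two determinants

Let $D'=\prod_{a\ge2}\mathsf e\big(\frac2{a(a+1)}\big)^{s(a)}=\exp\sum_{j\ge3}\frac{t_j-1}{2j}$.

**Lemma 14.** $D=\sqrt2\,(5/6)^{5/2}e^{17/4-3\gamma}A^{-6}$ *and* $D'=\sqrt{3/2}\;e^{5/9-\gamma/3}A^{-2}$.

*Proof.* By definition,
$$-2\log D=\sum_{a\ge3}\Big[s(a)\log\frac{(a-2)(a+3)}{a(a+1)}+2a+1+\frac3a+\frac3{a+1}\Big],$$
$$-2\log D'=\sum_{a\ge2}\Big[s(a)\log\frac{(a-1)(a+2)}{a(a+1)}+\frac13\Big(2a+1+\frac1a+\frac1{a+1}\Big)\Big].$$
Truncate at $a\le M$ and collect logarithms using
$$s(a+2)+s(a-3)-s(a)-s(a-1)=12a,\qquad s(a+1)+s(a-2)-s(a)-s(a-1)=4a.$$
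Put $S=\sum_{a\le M}a\log a$ and expand the boundary terms in $1/M$. Up to $o(1)$, the two logarithmic sums are
$$12S+5\log\tfrac65-\log2-(6M^2+6M+7)\log M+2M^2-2M+\tfrac{19}2,$$
$$4S+\log\tfrac23-(2M^2+2M+1)\log M+\tfrac23M^2-\tfrac23M+\tfrac{13}{18}.$$
The remaining terms sum, again up to $o(1)$, to
$$M^2+2M-18+6\log M+6\gamma\qquad\text{and}\qquad\tfrac13\big(M^2+2M-\tfrac{11}2+2\log M+2\gamma\big).$$
Insert the defining relation $S=(\frac12M^2+\frac12M+\frac1{12})\log M-\frac14M^2+\log A+o(1)$. ∎

### Proof of Theorem 2

Lemma 14 gives $y_0=\sqrt2\,\pi^{-5/2}e^{1/2-3\gamma}A^{-6}$. By Lemma 3, $P(G)/p_n=Y/y_0$. Proposition 10 with $F=1$ gives the convergence of moments. With $k=0,1,2$ it gives
$$\mathbb E\big[1_{\rm prim}(Y/y_0-F(X))^2\big]\to e^{-15/4}\,\mathbb E(W-F(\Pi))^2.\tag{17}$$
Let $F$ be the product over $3\le j\le L$ in the theorem, truncated at a large constant. The right side of (17) tends to $0$ as first the truncation level and then $L$ tend to infinity. Together with the Poisson limit for the cycle counts, this proves the other assertions. ∎

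### Proof of Theorem 1

The number $T(G)$ is the contraction along $G$ of the tensor $\frac13(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})$ on $\mathbb R^N$. Wick's formula gives
$$\mathbb ET=\frac{N(N+2)\cdots(N+4n-2)}{(4n-1)!!}\sim\frac{\sqrt\pi\,(2n)^{(N-1)/2}}{\Gamma(N/2)}.$$
For a standard Gaussian $N\times N$ matrix $Z$, it also gives
$$\mathbb ET^2=\frac1{(4n-1)!!}\,\mathbb E_Z\Big[\tfrac13(\operatorname{tr}ZZ^{\mathsf T})^2+\tfrac23\operatorname{tr}\big((ZZ^{\mathsf T})^2\big)\Big]^n.$$

In polar coordinates the radial part is $O(n^{(N^2-1)/2})$. On the unit sphere the bracket is at most $1-\frac23(1-\|Z\|_{\rm op}^2)\le e^{-c\,d^2}$, where $d$ is the distance to the unit matrices of rank one. These form a compact submanifold of codimension $(N-1)^2$, so the angular part is $O(n^{-(N-1)^2/2})$. Hence $\mathbb ET^2=O(n^{N-1})$, and $\hat T=T/\mathbb ET$ is bounded in $L^2$.

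Under the law $\hat T\,d\mathbb P$, first choose the vertex splittings uniformly, and then choose the pairing with weight $N^{\#\text{circuits}}$. If $t$ given disjoint pairs close $c$ circuits, they are all edges with probability $N^c/\prod_{i=1}^t(N+4n-2i)$. A given $j$-cycle follows the splittings with probability $3^{-j}$. By factorial moments, the $X_j$ converge under this law to independent Poisson variables with means $\mu_j\tau_j$, where $\tau_j=1+(N-1)3^{-j}$.

The limiting density $\prod_{j\ge1}\tau_j^{\Pi_j}e^{-\mu_j(\tau_j-1)}$ lies in $L^2$. By Cauchy–Schwarz and (17), we may replace "primitive" by "simple" and approximate $Y/y_0$ by bounded functions of the cycle counts. This yields
$$\mathbb E\big[1_{\rm prim}\hat T\,P/p_n\big]\to\exp\Big(-\mu_1\tau_1-\mu_2\tau_2+\sum_{j\ge3}\mu_j(\tau_j-1)(t_j-1)\Big)=e^{-15/4}\big(e^{-3/4}D'\big)^{N-1}.$$

By Stirling's formula,
$$\frac{2\,(4n-1)!!}{(n-1)!\,24^{n-1}}\sim\frac{24\sqrt2}{\pi}\Big(\frac23\Big)^nn!.$$
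Substitute these results and Lemma 14 into (1), and put $m=n-1$:
$$\beta_m^{\rm prim}\sim\frac{36\cdot3^{(N+1)/2}}{\pi\,\Gamma(2+\frac N2)A^{2N+4}}\exp\Big[-\frac32-\frac{N+8}3\Big(\gamma+\frac7{12}\Big)\Big]\;m!\,m^{3+N/2}.$$
Since $\frac13\big(\frac34-\frac7{12}\big)=\frac1{18}$, the constant equals $e^{(N+8)/18}C_\beta$. ∎

## References

1. P.-H. Balduf, *Statistics of Feynman amplitudes in φ⁴-theory*, JHEP 11 (2023) 160.
2. P.-H. Balduf, E. Panzer, *Renormalized tropical field theory*, arXiv:2512.21091.
3. P.-H. Balduf, K. Shaban, *Predicting Feynman periods in φ⁴-theory*, JHEP 11 (2024) 038.
4. P.-H. Balduf, J. Thürigen, *Primitive asymptotics in φ⁴ vector theory*, arXiv:2412.08617.
5. G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).
6. B. Bollobás, *A probabilistic proof of an asymptotic formula for the number of labelled regular graphs*, European J. Combin. 1 (1980).
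7. M. Borinsky, *Generating asymptotics for factorially divergent sequences*, Electron. J. Combin. 25 (2018).
8. M. Borinsky, *Renormalized asymptotic enumeration of Feynman diagrams*, Ann. Phys. 385 (2017).
9. M. Borinsky, *Tropicalized quantum field theory and global tropical sampling*, arXiv:2508.14263.
10. M. Borinsky, A. Favorito, *Feynman integrals at large loop order and the log-Γ distribution*, arXiv:2503.07803.
11. C. de Calan, V. Rivasseau, *Local existence of the Borel transform in Euclidean φ⁴₄*, Comm. Math. Phys. 82 (1981).
12. F. David, J. Feldman, V. Rivasseau, *On the large order behavior of φ⁴₄*, Comm. Math. Phys. 116 (1988).
13. A. Douady, C. Earle, *Conformally natural extension of homeomorphisms of the circle*, Acta Math. 157 (1986).
14. J. Feldman, J. Magnen, V. Rivasseau, R. Sénéor, *Bounds on completely convergent Euclidean Feynman graphs*, Comm. Math. Phys. 98 (1985).
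15. S. Janson, *Random regular graphs: asymptotic distributions and contiguity*, Combin. Probab. Comput. 4 (1995).
16. M. Kompaniets, E. Panzer, *Minimally subtracted six loop renormalization of O(n)-symmetric φ⁴ theory and critical exponents*, Phys. Rev. D 96 (2017) 036016.
17. L. Lipatov, *Divergence of the perturbation-theory series and the quasi-classical theory*, Sov. Phys. JETP 45 (1977).
18. J. Magnen, F. Nicolò, V. Rivasseau, R. Sénéor, *A Lipatov bound for φ⁴₄ Euclidean field theory*, Comm. Math. Phys. 108 (1987).
19. A. McKane, D. Wallace, O. de Alcantara Bonfim, *Non-perturbative renormalisation using dimensional regularisation: applications to the ε expansion*, J. Phys. A 17 (1984).
20. R. Robinson, N. Wormald, *Almost all cubic graphs are Hamiltonian*, Random Structures Algorithms 3 (1992).
21. O. Schnetz, *Quantum periods: a census of φ⁴-transcendentals*, Commun. Number Theory Phys. 4 (2010).
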